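\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\T{\mathcal{T}}
\def\N{\mathcal{N}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}

\begin{document}

\title[Rogue waves of the two-layer Euler equations]{Rogue waves of the two-layer Euler equations at the Kelvin--Helmholtz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two layers of ideal fluid sliding over each other in a channel, and let $\delta$ measure the excess of the shear over its critical value for long waves. For small $\delta>0$ we construct a solution of the full Euler equations, defined for all $t\in\R$, whose interface $y=\eta(x,t)$ is real analytic, is not flat, and satisfies
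$$|\eta(x,t)|\le \frac{C\delta}{1+\delta x^2+\delta^2t^2}.$$
This is an exact rogue wave: it emerges from the flat state at $t=-\infty$ and returns to it at $t=+\infty$, leaving no radiation. Its profile is close to a rational solution of the Boussinesq equation
$$\p_T^2Q+\p_X^2Q-\p_X^4Q-3\p_X^2(Q^2)=0.$$
We also prove that the threshold is sharp. Near the critical shear there is no small rogue wave for $\delta\le0$, and none of amplitude $o(\delta)$ for $\delta>0$.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

The two-layer Euler equations describe two ideal fluids, of constant densities $\rho_1,\rho_2>0$, which occupy
$$\Omega_1(t)=\{-h_1<y<\eta(x,t)\},\qquad \Omega_2(t)=\{\eta(x,t)<y<h_2\},\qquad x\in\R .$$
For $j=1,2$ they read
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&\rho_j(\p_t\mathbf u_j+\mathbf u_j\cdot\nabla\mathbf u_j)+\nabla p_j=-\rho_jg\,(0,1),\quad \operatorname{div}\mathbf u_j=0&&\text{in }\Omega_j(t),\\
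&\p_t\eta=\mathbf u_j\cdot(-\p_x\eta,1),\quad p_1=p_2&&\text{on }y=\eta,\\
&\mathbf u_j\cdot(0,1)=0&&\text{on the walls}.
\end{aligned}\right.
\end{equation}
The simplest solutions are the shear flows $\eta=0$, $\mathbf u_j=(U_j+\gamma_jy,0)$. The case $\gamma_1=\gamma_2=0$ is the classical problem of Kelvin and Helmholtz. We study perturbations which keep the vorticity of each layer:
\begin{equation}\label{psi}
\mathbf u_j=(U_j+\gamma_jy+\p_y\psi_j,\,-\p_x\psi_j),\qquad \Delta\psi_j=0,\qquad \psi_j=0\ \text{on the wall}.
\end{equation}
By a \emph{rogue wave} we mean a solution of \eqref{Euler}--\eqref{psi}, defined for all $t\in\R$, such that $\eta\not\equiv0$, $\eta\in H^\infty(\R^2)$, and $\psi_j$ is of class $H^\infty$ in its space-time domain. Every Sobolev norm of $\eta(\cdot,t)$ and $\psi_j(\cdot,t)$ then tends to zero as $t\to\pm\infty$. This asks for much more than dispersive decay, under which a wave spreads out but keeps its $L^2$ norm.

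Waves that ``appear from nowhere and disappear without a trace'' \cite{AAT} are well known in integrable models. The basic example is Peregrine's solution \cite{Per} of the cubic Schr\"odinger equation. Another is given by the Boussinesq equation
\begin{equation}\label{Bq}
\p_T^2Q+\p_X^2Q-\p_X^4Q-3\p_X^2(Q^2)=0,
\end{equation}
which has the rational solution \cite{AS,CD}
\begin{equation}\label{Q0}
Q_0(X,T)=2\p_X^2\log(X^2+T^2+3)=\frac{4(T^2-X^2+3)}{(X^2+T^2+3)^2}.
\end{equation}
Boussinesq equations were derived formally for marginally stable shear flows by Hickernell \cite{Hi}; see also \cite{HP}.

The question is whether the equations of fluid motion themselves have such solutions. Su \cite{Su} proved that water waves follow the Peregrine solution on long but finite time intervals, and Schneider and Thorin \cite{ST} obtained an approximation result for dispersive wave equations. Results of this kind do not describe the limits $t\to\pm\infty$. Exact rogue waves of non-integrable equations were recently found by Henninger \cite{He}, for semilinear wave equations with coefficients depending on space and time. As far as we know, none has been found for a surface or interfacial wave problem governed by the Euler equations.

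When $U_1\ne U_2$ the interface is a vortex sheet. Analytic sheets exist for a short time \cite{SSBF}, but the Cauchy problem is ill-posed in Sobolev spaces \cite{CO}. In fact the problem is elliptic in space-time, as shown by Lebeau \cite{Le}, Kamotski and Lebeau \cite{KL} and Wu \cite{Wu}. Duchon and Robert \cite{DR} constructed sheets which exist for $t\ge0$ and flatten as $t\to+\infty$, and reversing time gives sheets which flatten as $t\to-\infty$. A rogue wave has to do both, so it is a homoclinic orbit of the flat sheet. For the Hamiltonian structure and for spatially periodic waves near the onset of instability, we refer to Benjamin and Bridges \cite{BB}.

We shall show that rogue waves exist and determine where the small ones appear. Put $\sigma_1=1$ and $\sigma_2=-1$. After subtracting a common constant from $U_1$ and $U_2$, which is a Galilean transformation, we always assume that
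\begin{equation}\label{frame}
\sum_j\rho_j\Big(\frac{2U_j}{h_j}-\sigma_j\gamma_j\Big)=0 .
\end{equation}
Define
\begin{equation}\label{const}
\begin{aligned}
a&=\sum_j\frac{\rho_j}{h_j},&\qquad \delta&=\sum_j\rho_j\Big(\frac{U_j^2}{h_j}-\sigma_j\gamma_jU_j-\sigma_jg\Big),\\
b&=\frac13\sum_j\rho_jh_jU_j^2,&\qquad \kappa&=\sum_j\rho_j\Big(\frac{\sigma_jU_j^2}{2h_j^2}-\frac{\gamma_jU_j}{2h_j}+\frac{\sigma_j\gamma_j^2}{6}\Big).
\end{aligned}
\end{equation}
Suppose that $U_1\neq U_2$. By the dispersion relation \eqref{D} below, long waves are linearly stable if $\delta<0$, while every wavelength is unstable if $\delta\ge0$. We call a shear flow \emph{critical} if $U_1\ne U_2$ and $\delta=0$.

If $T$ is read as a second space variable, \eqref{Bq} is the travelling wave equation of KP-I and $Q_0$ is its lump \cite{MZ}. More generally, we call a solution $Q=2\p_X^2\log\Theta$ of \eqref{Bq} a \emph{lump} if $\Theta$ is a positive polynomial with leading part $(X^2+T^2)^n$, $n\ge1$. A function is called \emph{even} if it is invariant under $(X,T)\mapsto(-X,-T)$. An even lump is \emph{nondegenerate} if
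\begin{equation}\label{lin}
\p_T^2\varphi+\p_X^2\varphi-\p_X^4\varphi-6\p_X^2(Q\varphi)=0
\end{equation}
has no nonzero smooth even solution tending to zero at infinity. Liu and Wei \cite[Theorem 1]{LW} proved that, for $Q=Q_0$, every smooth solution of \eqref{lin} tending to zero at infinity is a linear combination of $\p_XQ_0$ and $\p_TQ_0$. These two functions are odd, so $Q_0$ is nondegenerate.

Finally, we attach to a rogue wave its flux
\begin{equation}\label{m}
m=-\psi_j|_{y=\eta}-U_j\eta-\tfrac12\gamma_j\eta^2 .
\end{equation}
The kinematic condition says that $\p_xm=\p_t\eta$, so $m\in L^2(\R^2)$ does not depend on $j$. We can now state the existence theorem.

\begin{theorem}\label{main}
Fix a critical shear flow with $\kappa\neq0$. Let $Q$ be $Q_0$, or any other nondegenerate even lump. Then every shear flow with $\delta>0$ whose parameters $(\rho_j,h_j,U_j,\gamma_j,g)$ are sufficiently close to the critical ones carries a rogue wave. Its interface is even and real analytic in $(x,t)$, and
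\begin{gather}
\Big|\eta(x,t)-\frac{\delta}{\kappa}\,Q\Big(\sqrt{\frac{\delta}{b}}\,x,\frac{\delta\, t}{\sqrt{ab}}\Big)\Big|\le C\delta^{3/2},\label{approx}\\
|\eta(x,t)|+|\nabla\psi_j(x,y,t)|\le\frac{C\delta}{1+\delta x^2+\delta^2t^2}.\label{decay}
\end{gather}
Moreover $\|(\eta,m)\|_{H^n(\R^2)}\le C_n\delta^{1/4}$ for every $n$. The constants do not depend on $\delta$.
\end{theorem}

The second theorem shows that, for small waves, the conditions on $\delta$ and $\kappa$ are necessary and the size of these solutions has the least possible order. No symmetry or long wave scaling is assumed.

\begin{theorem}\label{sharp}
Fix a critical shear flow. There exist $r_0,c>0$ and a neighbourhood of its parameters with the following property. If a shear flow in this neighbourhood carries a rogue wave with $\|(\eta,m)\|_{H^3(\R^2)}\le r_0$, then
$$\delta>0,\qquad \sup_{\R^2}\,(\kappa\eta)\ge\frac\delta2,\qquad |\kappa|\,\|\eta\|_{L^2(\R^2)}\ge c\,\delta^{1/4}.$$
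\end{theorem}

\begin{remark}
In the classical case $\gamma_1=\gamma_2=0$, $\rho_1>\rho_2$, $g>0$, condition \eqref{frame} gives
$$\delta=\frac{(U_1-U_2)^2}{h_1/\rho_1+h_2/\rho_2}-g(\rho_1-\rho_2),\qquad \kappa=\frac{\rho_1^2U_1^2}{2h_1^2}\Big(\frac1{\rho_1}-\frac1{\rho_2}\Big).$$
Thus $\kappa<0$ at the critical shear for \emph{all} depths and densities. Small rogue waves exist when $(U_1-U_2)^2$ is slightly larger than $g(\rho_1-\rho_2)(h_1/\rho_1+h_2/\rho_2)$. They do not exist when it is equal to this value or slightly smaller.
\end{remark}

\begin{remark}
Theorem \ref{main} also applies to a single homogeneous fluid. Take $\rho_j=h_j=1$, $U_1=1$, $\gamma_1=2(1+U_2)$ and $\gamma_2=0$. Then $\delta=U_2^2-2U_2-1$ vanishes at $U_2=1+\sqrt2$, where $\kappa=1+\frac23\sqrt2$. For slightly larger $U_2$ we obtain a nonstationary weak solution $\mathbf u$ of the Euler equations in a channel. Its vorticity is a negative measure, and \eqref{decay} gives
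$$\|\mathbf u(t)-\bar{\mathbf u}\|_{L^2(\R\times(-1,1))}^2\le \frac{C\delta^{1/2}}{1+\delta|t|},$$
where $\bar{\mathbf u}$ is the underlying monotone shear flow.
\end{remark}

\begin{remark}
For lumps of higher order and their nondegeneracy, see \cite{LWY} and \cite[Lemma 1.1]{GW}. Our proof needs two fluids and a velocity jump, so it does not settle the corresponding question for surface water waves. We make no claim of stability.
\end{remark}

Let us explain the proof. The usual obstruction to an exact rogue wave is that it excites linear waves, which travel off to infinity. For $\delta>0$ the dispersion relation has no real zero except the origin, so there are no such waves. We therefore never solve a Cauchy problem. We treat $t$ as a space variable and write \eqref{Euler} as a div-curl system for $(\eta,m)$ in the $(x,t)$ plane, whose long wave limit is \eqref{Bq}. The nonlinear terms lose one $x$-derivative. The velocity jump makes the Green function of the full linear system gain exactly this derivative, uniformly as $\delta\to0$ (Lemma \ref{symbol}), and a contraction argument closes. Pointwise bounds for the Green function then give \eqref{decay}.

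Several of the tools come from the theory of solitary waves. Liu, Wang, Wei and Yang \cite{LWWY} combined the nondegeneracy of the lump with pointwise bounds for the Green function of the full anisotropic operator to construct travelling waves of the Gross--Pitaevskii equation. Steady three-dimensional water waves were obtained from lumps in \cite{GLLWY,GW}; see also \cite{EG}. Deriving decay from a convolution inequality follows \cite{BL,Gr}, and Wiener algebras were used for vortex sheets in \cite{DR}. Theorem \ref{sharp} rests on exact versions, for \eqref{Euler}, of the identities by which de Bouard and Saut \cite{dBS} excluded solitary waves of KP-II.

In Section 2 we derive the div-curl system. Section 3 contains the estimates for the Green functions, and Section 4 deals with the linearization at the lump. Theorems \ref{main} and \ref{sharp} are proved in Sections 5 and 6.

\medskip
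\begin{center}{\bf Notation}\end{center}

Constants $c,C>0$ may change from line to line. They are uniform for parameters near the fixed critical flow, and $f\simeq f'$ means $cf\le f'\le Cf$. We write $\langle Z\rangle=(1+|Z|^2)^{1/2}$. The variable dual to $(x,t)$ is $\zeta=(k,\tau)$, and the Fourier transform is normalized so that it turns products into convolutions. The index $j$ is omitted when we work in one layer.

Taking $\sqrt{b/a}\,t$ as the new time and dividing the densities by $a$ replaces $(a,b,\delta,\kappa)$ by $(1,1,\delta/b,\kappa/b)$. Hence we assume from now on that
$$a=b=1 .$$

\section{The Euler equations as a div-curl system}

The unknown is $W=(\eta,m)\in H^\infty(\R^2)$, with $-h_1<\eta<h_2$. In each layer put
$$H=h+\sigma\eta,\qquad \bar u=U+\gamma\eta,\qquad f=-\big(m+U\eta+\tfrac12\gamma\eta^2\big),\qquad w=f/H .$$
In accordance with \eqref{m}, let $\psi(\cdot,t)$ be the bounded harmonic function which equals $f$ on the interface and $0$ on the wall. It is unique by the maximum principle, and it is of class $H^\infty$ in $(x,y,t)$ by elliptic regularity.

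\subsection{The conditions on the interface}
Let $\Lambda=\sigma(\psi_y-\eta_x\psi_x)|_{y=\eta}$, and define
\begin{align*}
P(W)&=\sum_j\sigma_j\rho_j\Big(\frac{\gamma_j}2\eta m+\frac{U_j\gamma_j+g}{2}\eta^2+\frac{\gamma_j^2}{6}\eta^3\Big),\\
A&=-\sum_j\rho_j\Lambda_j-\p_mP,\\
B&=\sum_j\rho_j\Big(\frac{\sigma_j}2|\nabla\psi_j|^2-(\bar u_j+\p_y\psi_j)\Lambda_j\Big)\Big|_{y=\eta}-\p_\eta P .
\end{align*}

\begin{lemma}\label{equiv}
The interface $\eta$ and the velocities \eqref{psi} solve \eqref{Euler}, for suitable pressures, if and only if
\begin{equation}\label{divcurl}
\eta_t=m_x,\qquad B_x+A_t=0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathbf u=(u,v)$. On the interface $v-u\eta_x=-\p_x(f+U\eta+\frac12\gamma\eta^2)=m_x$. So both kinematic conditions reduce to $\eta_t=m_x$, which we now assume.

Since $\mathbf u$ is divergence free and has constant vorticity, $\p_t\mathbf u+\mathbf u\cdot\nabla\mathbf u$ is a gradient. The momentum equation therefore defines $p_j$ up to a function of $t$. Take its scalar product with $(1,\eta_x)$ on the interface. By the kinematic condition the terms containing the vorticity cancel, and the traces on $y=\eta$ satisfy
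$$-\frac1\rho\,\p_xp=\p_t(u+v\eta_x)+\p_x\Big(\frac{u^2+v^2}2-v\eta_t+g\eta\Big).$$
Here
$$u+v\eta_x=\bar u+\sigma\Lambda,\qquad \frac{u^2+v^2}2-v\eta_t=\frac{\bar u^2}2+\sigma(\bar u+\psi_y)\Lambda-\frac{|\nabla\psi|^2}{2}.$$
Multiplying by $-\sigma_j\rho_j$, adding, and using $\eta_t=m_x$, we get $\p_x(p_1-p_2)=A_t+B_x$. If this vanishes, the free functions of $t$ can be chosen so that $p_1=p_2$. The converse is immediate.
\end{proof}

\subsection{Flattening the layers}
Let $s=(h+\sigma y)/H\in[0,1]$ and write
$$\psi=(h+\sigma y)\,w+\chi(x,t,s),\qquad \chi|_{s=0}=\chi|_{s=1}=0 .$$
Then $\psi_x=\lambda$ and $\sigma\psi_y=w+\nu$, where
\begin{equation}\label{lambda}
\lambda=sHw_x+\chi_x-sH_x\nu,\qquad \nu=\chi_s/H,\qquad \int_0^1\nu\,ds=0 .
\end{equation}
Laplace's equation becomes
\begin{equation}\label{flat}
\p_x(H\lambda)+\p_s(\nu-sH_x\lambda)=0 .
\end{equation}
We have $\Lambda=w+\beta$ with $\beta=(\nu-H_x\lambda)|_{s=1}$. Multiplying \eqref{flat} by $s$ and integrating gives
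\begin{equation}\label{beta}
\beta=-\p_x\int_0^1sH\lambda\,ds-H_x\int_0^1s\lambda\,ds .
\end{equation}
Set $\mathcal L_0(W)=\sum_j\rho_jf_j^2/(2H_j)-P$. Substitution in the definitions of $A$ and $B$ yields
\begin{equation}\label{AB}
\begin{aligned}
A&=\p_m\mathcal L_0-\sum_j\rho_j\beta_j,\\
B&=\p_\eta\mathcal L_0-\sum_j\rho_j(\bar u_j+\sigma_jw_j)\beta_j+\sum_j\sigma_j\rho_j\Big(\frac{\lambda_j^2+\nu_j^2}2-\nu_j\beta_j\Big)\Big|_{s=1}.
\end{aligned}
\end{equation}
By \eqref{frame}, the Taylor series of $\mathcal L_0$ has no term in $\eta m$. With the constants \eqref{const} it reads
\begin{equation}\label{ell}
\mathcal L_0=\frac12m^2+\frac\delta2\eta^2+\ell(W),\qquad \ell(W)=-\kappa\eta^3+O\big(|m||W|^2+|W|^4\big).
\end{equation}

Let $G=(G^1,G^2)=(\chi_x,\chi_s)$. We rewrite \eqref{flat} as
\begin{equation}\label{chi}
h\chi_{xx}+h^{-1}\chi_{ss}=-\p_xF^1-\p_sF^2,
\end{equation}
where
$$F^1=sH^2w_x+\sigma\eta G^1-sH_xG^2,\qquad F^2=(H^{-1}-h^{-1})G^2-sH_x\lambda .$$
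We call a function of $(s,W,W_x,G_1,G_2)$ a \emph{remainder} if it is polynomial in $s$ and analytic near zero in the other variables, and if each monomial of its Taylor series in those variables has degree at least two and contains a component of $W_x$, $G_1$ or $G_2$. With $\mathbf c=(U,1)$ we have
$$F=F^{\rm lin}+F^{\rm nl},\qquad F^{\rm lin}=(-sh\,\mathbf c\cdot W_x,\,0),$$
where $F^{\rm nl}$ is a remainder which is affine in $G$.

\section{The Green functions}

\subsection{The Green function of a layer}
For $k\in\R$ and $F\in C([0,1];\mathbb C^2)$, let $\chi$ solve
$$h^{-1}\chi''-hk^2\chi=-ikF^1-(F^2)',\qquad \chi(0)=\chi(1)=0,$$
and put $\T(k)F=(ik\chi,\chi')$. Then \eqref{chi} takes the form $G=\T(D_x)F$.

\begin{lemma}\label{strip}
In the supremum norm on $[0,1]$,
$$\|\T(k)F\|\le C\min\{1,|k|\}\|F^1\|+C\|F^2\| .$$
The map $k\mapsto\T(k)$ is smooth, and its derivatives grow at most polynomially.
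\end{lemma}

\begin{proof}
Let $q=h|k|$. We have $\chi=h\int_0^1(ik\mathsf gF^1-\p_{s'}\mathsf g\,F^2)\,ds'$, where
$$\mathsf g(s,s')=\frac{\sinh(q\min\{s,s'\})\,\sinh(q-q\max\{s,s'\})}{q\sinh q}.$$
For $s\ne s'$,
$$(1+q)^2\mathsf g+(1+q)|\nabla\mathsf g|+|\p_s\p_{s'}\mathsf g|\le C(1+q)e^{-q|s-s'|},$$
and $\p_s\p_{s'}\mathsf g$ also contains a unit Dirac mass on the diagonal. This gives the estimate. It also shows that $R_k=(h^2k^2-\p_s^2)^{-1}$ and $R_k\p_s$ are bounded from $C^0$ to $C^1$, uniformly in $k$. The last assertion now follows from $\p_kR_k=-2h^2kR_k^2$.
\end{proof}

For $F=F^{\rm lin}$ the solution is $\hat\chi=\big(s-\frac{\sinh hks}{\sinh hk}\big)\mathbf c\cdot\hat W$. Hence the linear part of $\beta$ is $-\Gamma(D_x)\,\mathbf c\cdot W$, where
\begin{equation}\label{Gamma}
\Gamma(k)=k\coth hk-\frac1h\simeq\frac{k^2}{1+|k|},\qquad \Gamma(k)=\frac{hk^2}3+O(k^4).
\end{equation}
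It follows from \eqref{AB} and \eqref{ell} that
\begin{equation}\label{split}
(B,A)=\mathbf L(D_x)W+N(W),\qquad N(W)=\nabla\ell(W)+R(W),
\end{equation}
with
\begin{align}
\mathbf L(k)&=\operatorname{diag}(\delta,1)+\sum_j\rho_j\Gamma_j(k)\,\mathbf c_j\otimes\mathbf c_j,\notag\\
R(W)&=\Big(F^{\rm bd}-\sum_j\frac{\rho_j}{h_j}\big(\T_j(D_x)F_j^{\rm nl}\big)^{(2)}\,\mathbf c_j\Big)\Big|_{s=1}.\label{R}
\end{align}
Here $F^{\rm bd}$ is a remainder and the superscript $(2)$ denotes the second component.

To estimate $R$, let $\varpi\ge1$ be a continuous weight with $\varpi(\zeta+\zeta')\le\varpi(\zeta)\varpi(\zeta')$. For functions of $(x,t)$ or of $(x,t,s)$ define
$$|f|_p=\|\varpi\hat f\|_{L^p(\R^2;C[0,1])}\quad(p=1,2),\qquad \|W\|_\varpi=|W|_1+|W_x|_1 .$$
Young's inequality gives $|ff'|_p\le|f|_1|f'|_p$.

\begin{lemma}\label{rem}
There are $r_1,C>0$, independent of $\varpi$, such that the following holds. If $\|W\|_\varpi<r_1$ and $|W|_2+|W_x|_2<\infty$, then $G=\T(D_x)F$ has a unique solution with $|G|_1+|G|_2<\infty$, and
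\begin{equation}\label{tame}
|G|_p\le C|W_x|_p,\qquad |F^{\rm nl}|_p+|R(W)|_p\le C\|W\|_\varpi|W_x|_p,\qquad p=1,2 .
\end{equation}
Complex valued $W$ are allowed, and $G$ and $R$ depend holomorphically on $W$ in these norms. For real $W\in H^\infty$, this solution corresponds to the function $\psi$ of Section 2.
\end{lemma}

\begin{proof}
We have $F=\mathbf b\,w_x+\mathbf M G$, where $\mathbf b$ and $\mathbf M$ are polynomial in $s$ and analytic in $(\eta,\eta_x)$, and $\mathbf M$ vanishes for $\eta=\eta_x=0$. Expanding in power series, we obtain
$$|\mathbf b\,w_x|_p\le C|W_x|_p,\qquad |\mathbf MG|_p\le C\|W\|_\varpi|G|_p .$$
By Lemma \ref{strip}, the Neumann series $G=\sum_{n\ge0}(\T\mathbf M)^n\T(\mathbf b\,w_x)$ converges for small $r_1$. This gives existence, uniqueness, holomorphy and the first bound. For the second, estimate one factor $W_x$ or $G$ in each monomial of a remainder by $|\cdot|_p$, and the other factors by $|\cdot|_1$.

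For real $W\in H^\infty$, the function $\chi$ given by $\mathsf g$ is a bounded weak solution of \eqref{chi}, of class $C^1$ in $(x,s)$. It thus defines a bounded harmonic function with the boundary values of $\psi$, which must be $\psi$.
\end{proof}

\subsection{The Green function in space-time}
System \eqref{divcurl} says that $\hat W$ is parallel to $\zeta$ and that $\zeta\cdot(\mathbf L\hat W+\hat N)=0$. The dispersion relation is therefore $\mathcal D=0$, where
\begin{equation}\label{D}
\mathcal D(\zeta)=\zeta\cdot\mathbf L(k)\zeta=\delta k^2+\tau^2+\sum_j\rho_j\Gamma_j(k)(\tau+U_jk)^2 .
\end{equation}
Wherever $\mathcal D\neq0$, the system is equivalent to
\begin{equation}\label{conv}
\hat W=-\frac{\zeta\,(\zeta\cdot\hat N)}{\mathcal D(\zeta)} .
\end{equation}
Since $U_1\ne U_2$, the linear forms $\tau+U_jk$ are independent, and \eqref{Gamma} gives
\begin{equation}\label{coerc}
\sum_j\rho_j\Gamma_j(k)(\tau+U_jk)^2\simeq\frac{k^2|\zeta|^2}{1+|k|}.
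\end{equation}

Until the end of Section 5 we assume $\kappa\ne0$ and $\delta=\e^2$ with $0<\e<1$. We introduce
\begin{equation}\label{scale}
Z=(X,T)=(\e x,\e^2t),\qquad \eta=\frac{\e^2}\kappa V_1(Z),\qquad m=\frac{\e^3}\kappa V_2(Z).
\end{equation}
Let $\xi=(\xi_1,\xi_2)$ be dual to $Z$, and let $N_\e(V)$ be $\kappa\e^{-4}N(W)$ regarded as a function of $Z$. Then \eqref{conv} becomes
\begin{equation}\label{fixed}
V=-M_\e(D)N_\e(V),\qquad M_\e(\xi)=\frac1{d_\e(\xi)}\begin{pmatrix}\xi_1^2&\e\xi_1\xi_2\\ \xi_1\xi_2&\e\xi_2^2\end{pmatrix},
\end{equation}
where
$$d_\e(\xi)=|\xi|^2+\sum_j\rho_j\e^{-2}\Gamma_j(\e\xi_1)(U_j\xi_1+\e\xi_2)^2 .$$
We define $M_0$ by the same formula, with $\e=0$ and $d_0=|\xi|^2+\xi_1^4$.

We say that a family of symbols $E(\xi)$, with values in the bounded operators between two Banach spaces, is \emph{admissible} if for some $C$ and $n_0$ independent of $\e$,
$$\|\p^\alpha E(\xi)\|\le C|\xi|^{-|\alpha|}(1+|\xi|)^{n_0},\qquad |\alpha|\le3,\quad \xi\ne0 .$$
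Sums and products of admissible families are admissible. Polynomials are admissible, and so is $\T(\e\xi_1)$ by Lemma \ref{strip}.

\begin{lemma}\label{symbol}
The family $M_\e$ is admissible, and for $0\le\e<1$,
$$(1+|\xi_1|)\,|M_\e(\xi)|\le C,\qquad |M_\e(\xi)-M_0(\xi)|\le C\e .$$
\end{lemma}

\begin{proof}
Put $\varrho=1+\e|\xi_1|$. Since $1+\e^2\xi_1^2/\varrho\simeq\varrho$, we get from \eqref{coerc} that
$$d_\e\simeq\xi_1^2+\varrho\,\xi_2^2+\xi_1^4/\varrho .$$
We have $\e(1+|\xi_1|)\le\varrho\le1+|\xi_1|$, and the last two terms add up to at least $2\xi_1^2|\xi_2|$. Hence
$$(1+|\xi_1|)\big(\xi_1^2+|\xi_1\xi_2|+\e\xi_2^2\big)\le Cd_\e,$$
which is the first bound.

The second column of $M_\e$ is $O(\e)$ because $d_\e\ge|\xi|^2$. If $\e|\xi_1|\ge1$, the first columns of $M_\e$ and $M_0$ are both $O(\e)$ by the first bound. If $\e|\xi_1|\le1$, then \eqref{Gamma} and $b=1$ give
$$|d_\e-d_0|\le C\big(\e|\xi_1|^3|\xi_2|+\e^2\xi_1^2\xi_2^2+\e^2\xi_1^6\big)\le C\e|\xi_1|\,d_0 .$$
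So the first columns differ by at most $C\e|\xi_1||M_\e|\le C\e$.

Finally, $\Gamma_j(k)/k^2$ is smooth and has bounded derivatives of all orders. Therefore $|\p^\alpha d_\e|\le C|\xi|^{2-|\alpha|}(1+|\xi|)^5$ for $|\alpha|\le3$. Together with $d_\e\ge|\xi|^2$, this shows that $M_\e$ is admissible.
\end{proof}

\begin{lemma}\label{kernel}
Let $E$ be admissible and let $n$ be an integer with $2n\ge n_0+3$. If $\langle\xi\rangle^{2n}\hat f\in L^1$, then
$$\|E(D)f(Z)\|\le C\int_{\R^2}\langle Z-Z'\rangle^{-2}\,\|(1-\Delta)^nf(Z')\|\,dZ' .$$
\end{lemma}

\begin{proof}
Decompose $\langle\xi\rangle^{-2n}E(\xi)$ by a smooth dyadic partition of unity. Integrating by parts up to three times, we see that the piece supported in $|\xi|\simeq2^l$ has a kernel bounded by $C4^l(1+2^l)^{-3}(1+2^l|Z|)^{-3}$. The sum of these bounds over $l\in\mathbb Z$ is at most $C\langle Z\rangle^{-2}$.
\end{proof}

\section{The linearized Boussinesq operator}

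For $\theta>0$ define spaces $\Y$ and $\X$ of functions of $Z$ by the norms
$$\|f\|_\Y=\|e^{\theta|\xi|}\hat f\|_{L^1}+\|e^{\theta|\xi|}\hat f\|_{L^2},\qquad \|f\|_\X=\|f\|_\Y+\|\p_Xf\|_\Y .$$
Both are Banach algebras. Their elements are real analytic, belong to $H^\infty$ and tend to zero at infinity. We use the same notation for vectors, and for functions which also depend on $s$, with the supremum over $s$ taken inside the integrals. The real even functions in $\X$ form a closed subspace $\X_e$. By Lemma \ref{symbol},
\begin{equation}\label{op}
\|M_\e(D)\|_{\Y\to\X}\le C,\qquad \|M_\e(D)-M_0(D)\|_{\X\to\X}\le C\e .
\end{equation}

\begin{lemma}\label{lump}
Let $Q$ be an even lump. If $\theta$ is small, then $V^*=3M_0(D)(Q^2,0)$ belongs to $\X_e$, and $V_1^*=Q$.
\end{lemma}

\begin{proof}
We have $\Theta(Z)\simeq\langle Z\rangle^{2n}$ and $|\Theta(Z+iZ')-\Theta(Z)|\le C|Z'|\langle Z\rangle^{2n-1}$ for $|Z'|\le1$. So for small $\theta$ the rational function $Q$ is holomorphic near the tube $|Z'|\le2\theta$ and is bounded there by $C\langle Z\rangle^{-2}$. Shifting the contour gives $|\widehat{Q^2}|\le Ce^{-2\theta|\xi|}$, and hence $V^*\in\X_e$. The Fourier transform of \eqref{Bq} is $d_0\hat Q=3\xi_1^2\widehat{Q^2}$, that is, $V_1^*=Q$.
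\end{proof}

We fix such a $\theta$.

\begin{proposition}\label{inv}
If $Q$ is nondegenerate, the operator $\mathcal A\Phi=\Phi-6M_0(D)(Q\Phi_1,0)$ is an isomorphism of $\X_e$.
\end{proposition}

\begin{proof}
The operator is triangular. It is therefore enough to invert $I-6\mathcal C$ on scalar functions, where $\widehat{\mathcal C\varphi}=\xi_1^2d_0^{-1}\widehat{Q\varphi}$.

We claim that $\mathcal C$ is compact on $\X$. The symbol $\xi_1^2/d_0$ is bounded by $(1+\xi_1^2)^{-1}$ and by $(2|\xi_2|)^{-1}$, so it tends to zero at infinity. Up to an arbitrarily small error in operator norm, we may thus restrict the symbol to a closed disc $K$ and replace $\hat Q$ by a function in $C_c^\infty$. Convolution with such a function is compact from $L^1(\R^2)$ to $C(K)$ by the Arzel\`a--Ascoli theorem. This proves the claim.

If $\varphi\in\X_e$ and $\varphi=6\mathcal C\varphi$, then $\varphi$ is a smooth even solution of \eqref{lin} which tends to zero at infinity. Hence $\varphi=0$, and the Fredholm alternative completes the proof.
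\end{proof}

\section{The nonlinear problem and proof of Theorem \ref{main}}

\begin{proposition}\label{exist}
For small $\e$, equation \eqref{fixed} has a solution $V\in\X_e$ with $\|V-V^*\|_\X\le C\e$. The corresponding $G_j$, as functions of $(Z,s)$, satisfy $\|G_j\|_\Y\le C\e^3$.
\end{proposition}

\begin{proof}
Let $V$ lie in the complex ball $\|V-V^*\|_\X<2$, and define $W$ by \eqref{scale}. We use Lemma \ref{rem} with the weight
$$\varpi(k,\tau)=\exp\big(\theta\,|(k/\e,\tau/\e^2)|\big).$$
For this weight, the $\Y$ norm of a function in the variable $Z$ equals $|\cdot|_1+\e^{3/2}|\cdot|_2$. We have $\|W\|_\varpi\le C\e^2$ and $\|W_x\|_\Y\le C\e^3$, so \eqref{tame} gives
$$\|G_j\|_\Y\le C\e^3,\qquad \|R(W)\|_\Y\le C\e^5 .$$
Apart from the multiples of $\eta^2$, each monomial of $\nabla\ell(W)$ is either quadratic with a factor $m$ or at least cubic. The sum of these monomials is $O(\e^5)$ in $\Y$. By \eqref{ell} and \eqref{split} we conclude that
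$$N_\e(V)=(-3V_1^2,\kappa'V_1^2)+\e R_\e(V),\qquad \|R_\e(V)\|_\Y\le C,$$
where $\kappa'$ is a bounded constant and $R_\e$ is holomorphic.

The second column of $M_0$ vanishes. Hence \eqref{fixed} reads $V=3M_0(D)(V_1^2,0)+\mathcal E_\e(V)$, where
$$\mathcal E_\e(V)=(M_\e-M_0)(D)(3V_1^2,-\kappa'V_1^2)-\e M_\e(D)R_\e(V).$$
Since $\X$ is an algebra, \eqref{op} gives $\|\mathcal E_\e(V)\|_\X\le C\e$. By Cauchy's estimate, $\mathcal E_\e$ has Lipschitz constant at most $C\e$ on the ball $\|V-V^*\|_\X\le1$.

If $W$ is real and even, then $\chi$ is real and even by uniqueness. In that case $\lambda$ is odd, while $\nu$, $\beta$, $A$ and $B$ are even. The symbols $\mathbf L$ and $M_\e$ are real and even, so $\mathcal E_\e$ preserves $\X_e$.

Setting $V=V^*+\Phi$, we arrive at
$$\Phi=\mathcal A^{-1}\big(3M_0(D)(\Phi_1^2,0)+\mathcal E_\e(V^*+\Phi)\big).$$
By Proposition \ref{inv}, if $C_1$ is large and then $\e$ is small, the right hand side is a contraction of $\{\Phi\in\X_e:\|\Phi\|_\X\le C_1\e\}$ into itself.
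\end{proof}

\begin{proposition}\label{point}
For small $\e$, this solution satisfies
$$|V|+|\p_XV|+\e^{-2}|G_j|\le C\langle Z\rangle^{-2}.$$
\end{proposition}

\begin{proof}
Put $\mathcal U=(V,\e^{-2}G_1,\e^{-2}G_2)$ and
$$\omega(Z)=\sup\big\{|\mathcal U(Z',s)|:\ |Z'-Z|\le1,\ 0\le s\le1\big\}.$$

Step 1. We derive a convolution inequality for $\omega$. Let
$$\mathcal Q=\e^{-4}\big(\nabla\ell,F^{\rm bd},F_1^{\rm nl},F_2^{\rm nl}\big).$$
This is a function of $(s,\mathcal U,\p_XV)$ which vanishes to second order at $\mathcal U=0$, $\p_XV=0$. On bounded sets its derivatives are bounded uniformly in $\e$. By \eqref{split}, \eqref{R} and \eqref{fixed}, $V$ is obtained from $\mathcal Q$ by an admissible multiplier, whose values act on continuous functions of $s$. The same is true of
$$\e^{-2}G=\T(\e D_X)\big(\e^{-2}F^{\rm lin}+\e^{-2}F^{\rm nl}\big),$$
because $\e^{-2}F^{\rm lin}$ is linear in $\p_XV$ with bounded coefficients. Thus $(\mathcal U,\p_XV)=E(D)\mathcal Q$ with $E$ admissible.

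By Proposition \ref{exist}, $\|\mathcal U\|_\Y\le C$. So all $Z$-derivatives of $\mathcal U$ are bounded uniformly in $\e$ and $s$. Interpolation on a unit disc gives $|\p_Z^\alpha\mathcal U|\le C_\alpha\omega^{3/4}$ for every $\alpha$. Consequently $|(1-\Delta_Z)^n\mathcal Q|\le C\omega^{3/2}$, and Lemma \ref{kernel} yields
\begin{equation}\label{ineq}
\omega+|\p_XV|\le C\,\langle\cdot\rangle^{-2}*\omega^{3/2}.
\end{equation}

Step 2. We show that the tail of $\omega$ is small in $L^2$. The coefficient of $\chi_{ss}$ in \eqref{flat} is $(1+s^2H_x^2)/H$. Hence $\p_sG=(\chi_{xs},\chi_{ss})$ is a linear combination of $G$, $G_x$, $W_x$ and $W_{xx}$, with coefficients that are uniformly bounded together with their $Z$-derivatives. It follows from Proposition \ref{exist} that $\mathcal U-(V^*,0,0)$ is $O(\e)$ in $H^1\big((0,1);H^2(\R^2)\big)$. Sobolev's inequality on unit discs then gives, for $R>1$,
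\begin{equation}\label{tail}
\|\omega\|_{L^2(|Z|>R)}\le C\|V^*\|_{H^2(|Z|>R-1)}+C\e .
\end{equation}

Step 3. For $L\ge1$ let $\phi_L=\min\{\langle Z\rangle,L\}^{1/3}$, so that $\phi_L(Z)\le2\langle Z-Z'\rangle^{1/3}\phi_L(Z')$. Since $\langle\cdot\rangle^{-5/3}\in L^{4/3}(\R^2)$, H\"older's inequality and \eqref{ineq} give
$$\|\phi_L\omega\|_{L^\infty}\le C\|\phi_L\omega^{3/2}\|_{L^4}\le C_R+C\|\omega\|_{L^2(|Z|>R)}^{1/2}\|\phi_L\omega\|_{L^\infty}.$$
By \eqref{tail}, the last term can be absorbed if $R$ is large and $\e$ is small. Letting $L\to\infty$, we get $\omega\le C\langle Z\rangle^{-1/3}$.

The convolution $\langle\cdot\rangle^{-2}*\langle\cdot\rangle^{-q}$ is $O(\langle Z\rangle^{-q}\log(2+|Z|))$ for $0<q\le2$ and $O(\langle Z\rangle^{-2})$ for $q>2$. So \eqref{ineq} improves a decay exponent $q$ of $\omega$ to any exponent below $3q/2$ if $q\le4/3$, and to $2$ if $q>4/3$. Finitely many iterations prove the proposition.
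\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be given by Proposition \ref{exist} and $W$ by \eqref{scale}. Then $W$ is real, even and analytic, and $\|W\|_{H^n}\le C_n\e^{1/2}=C_n\delta^{1/4}$. Since $\mathcal D>0$ away from the origin, \eqref{fixed} is equivalent to \eqref{divcurl}. By Lemma \ref{equiv} we have a solution of \eqref{Euler}.

The bound $\|V_1-Q\|_{L^\infty}\le C\e$ is \eqref{approx}. In particular $\eta\not\equiv0$, so the solution is a rogue wave. Finally, $|\nabla\psi|\le C(|W|+|W_x|+|G|)$ by \eqref{lambda}, and \eqref{decay} follows from Proposition \ref{point}.
\end{proof}

\section{Integral identities and proof of Theorem \ref{sharp}}

In this section $\delta$ may have either sign and $\kappa$ may vanish. Integrals without a stated domain are over the $(x,t)$ plane, and $\|\cdot\|$ is the norm of $L^2(\R^2)$. With $I_1=(-h_1,\eta)$ and $I_2=(\eta,h_2)$, define
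$$\mathcal L=\sum_j\frac{\rho_j}2\int_{I_j}|\nabla\psi_j|^2dy-P,\qquad \mathcal K=\sum_j\rho_j\int_{I_j}(\p_x\psi_j)^2dy .$$

\begin{lemma}\label{poho}
Every rogue wave satisfies
$$\int\mathcal L=\int Am,\qquad \int\mathcal L=\int B\eta+\int\mathcal K,\qquad \int Am+\int B\eta=0 .$$
\end{lemma}

\begin{proof}
Let a prime denote either $\p_x$ or $\p_t$. The function $\psi$ is harmonic, $\psi'=0$ on the wall, and $\psi'=-m'-(\bar u+\psi_y)\eta'$ on the interface. Therefore
$$\Big(\frac12\int_I|\nabla\psi|^2dy\Big)'=\Big(\frac\sigma2|\nabla\psi|^2-(\bar u+\psi_y)\Lambda\Big)\Big|_{y=\eta}\eta'-\Lambda m'+\p_x\int_I\psi_x\psi'\,dy .$$
Summing over the layers gives
$$\mathcal L'=B\eta'+Am'+\p_x\sum_j\rho_j\int_{I_j}\p_x\psi_j\,\psi_j'\,dy .$$
Using \eqref{divcurl}, we obtain the conservation laws
$$\p_t(\mathcal L-Am)=\p_x\Big(Bm+\sum_j\rho_j\int_{I_j}\p_x\psi_j\,\p_t\psi_j\,dy\Big),\qquad \p_x(\mathcal L-B\eta-\mathcal K)=\p_t(A\eta).$$
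All the densities are at least quadratic, so they lie in $L^1(\R^2)$. An integrable divergence free vector field has zero integral, since its Fourier transform is continuous and orthogonal to $\zeta$. This proves the first two identities. The third follows from Plancherel's theorem, because $\hat W$ is parallel to $\zeta$ and $(\hat B,\hat A)$ is orthogonal to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\mu\in(0,1)$ be a small number, to be fixed at the end. We choose $r_0\le\mu$ and the neighbourhood depending on $\mu$. Constants without a subscript do not depend on $\mu$. Put
$$\N^2=\|m\|^2+\|W_x\|^2 .$$
Then $\N>0$, since $\eta\not\equiv0$. We use Lemma \ref{rem} with $\varpi=1$, which is possible because $\|W\|_\varpi\le C\|W\|_{H^3}\le Cr_0$.

From $\eta_t=m_x$ we get $\sup_t\int_\R\eta^2dx\le2\|m\|\|\eta_x\|$. Also $\int_\R\sup_x\eta^2\,dt\le2\|\eta\|\|\eta_x\|$. Hence
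\begin{equation}\label{GN}
\|\eta\|_{L^4}^4\le4\|\eta\|\,\|m\|\,\|\eta_x\|^2,\qquad \|W\|_{L^4}^2\le Cr_0\N .
\end{equation}

Step 1. We show that short waves are negligible. Shrink the neighbourhood so that $|\delta|$ is small compared with $\mu^2$. By \eqref{D} and \eqref{coerc}, $\mathcal D\ge c_\mu|k||\zeta|^2$ for $|k|\ge\mu$. So \eqref{conv}, \eqref{split} and \eqref{tame} give
$$\|1_{|D_x|\ge\mu}W_x\|\le C_\mu\big(\|\p_x\nabla\ell(W)\|+\|R(W)\|\big)\le C_\mu r_0\N\le\mu\N,$$
if $r_0$ is small. In particular $\|m_x\|\le2\mu\N$.

By Lemma \ref{strip}, the Fourier transform of $\T(D_x)F^{\rm lin}$ is bounded by $C\min\{1,|k|\}|k\hat W|$. Together with \eqref{tame}, this gives $|G|_2\le C\mu\N$. It now follows from \eqref{lambda} that, uniformly in $s\in[0,1]$,
\begin{equation}\label{long}
\|\lambda+sU\eta_x\|+\|\nu\|+\|\beta\|\le C\mu\N .
\end{equation}

Step 2. We evaluate the integrals in Lemma \ref{poho}. Write $\equiv$ for equality up to $O(\mu\N^2)$, and set
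$$J_0=\delta\|\eta\|^2,\qquad J_1=\|m\|^2,\qquad J_2=\|\eta_x\|^2,\qquad J_3=\kappa\int\eta^3 .$$
By \eqref{GN} we have $\int(|m||W|^2+|W|^4)\equiv0$. So \eqref{ell} gives
$$\int\mathcal L_0\equiv\frac{J_0+J_1}2-J_3,\qquad \int m\,\p_m\mathcal L_0\equiv J_1,\qquad \int\eta\,\p_\eta\mathcal L_0\equiv J_0-3J_3 .$$
In the flat variables,
$$\mathcal L=\mathcal L_0+\sum_j\frac{\rho_jH_j}2\int_0^1(\lambda_j^2+\nu_j^2)\,ds,\qquad \mathcal K=\sum_j\rho_jH_j\int_0^1\lambda_j^2\,ds .$$
Thus \eqref{long} and $b=1$ imply
$$\int\mathcal K\equiv J_2,\qquad \int\mathcal L\equiv\frac{J_0+J_1+J_2}2-J_3 .$$
Next, \eqref{beta}, an integration by parts and \eqref{long} give
$$\int\beta\eta=\int\eta_x\int_0^1sH\lambda\,ds-\int\eta H_x\int_0^1s\lambda\,ds\equiv-\frac{hU}3J_2 .$$
The other terms that \eqref{AB} contributes to $\int Am$ and $\int B\eta$ are bounded by
$$C\sum_j\Big(\big(\|m\|+\|W\|_{L^4}^2\big)\|\beta_j\|+r_0\big\|(\lambda_j,\nu_j,\beta_j)|_{s=1}\big\|^2\Big)\le C\mu\N^2 .$$
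Therefore
$$\int Am\equiv J_1,\qquad \int B\eta\equiv J_0+J_2-3J_3 .$$

Step 3. The three identities of Lemma \ref{poho} together give $\int\mathcal K=2\int Am$, so $J_2\equiv2J_1$. The first and the third then become $J_0+J_1\equiv2J_3$ and $J_0+3J_1\equiv3J_3$. Hence $J_3\equiv2J_1$ and $J_0\equiv3J_1$. Since $\N^2\equiv J_1+J_2\equiv3J_1$, we obtain
$$\delta\|\eta\|^2=\big(1+O(\mu)\big)\N^2,\qquad \kappa\int\eta^3=\Big(\frac23+O(\mu)\Big)\N^2 .$$
Now fix $\mu$ small. The first relation shows that $\delta>0$. The two together give $\kappa\int\eta^3\ge\frac\delta2\|\eta\|^2$, and so $\sup(\kappa\eta)\ge\delta/2$. Finally, by \eqref{GN},
$$\N^2\le C|\kappa|\,\|\eta\|\,\|\eta\|_{L^4}^2\le C|\kappa|\,\|\eta\|^{3/2}\N^{3/2}.$$
Thus $\delta^{1/2}\|\eta\|\le C\N\le C\kappa^2\|\eta\|^3$, which is the last assertion.
\end{proof}

\end{document}
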